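\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Generalizing the same-set hitting theorem]{Generalizing the H\k{a}z\l a--Holenstein--Mossel theorem on same-set hitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

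\begin{abstract}
A joint distribution of finitely many letters, with equal marginals, is called \emph{same-set hitting} if the words produced by $n$ independent samples all fall into any given dense set with a probability bounded below independently of $n$. Szemer\'edi's theorem over finite fields is a statement of this kind. It is necessary that every constant tuple have positive probability. H\k{a}z\l a, Holenstein and Mossel proved that this is sufficient for two words, and for more words under a bound on maximal correlation. They left the general case open.

We prove that the condition is always sufficient. In particular, a dense subset of $\mathbb{F}_p^n$ contains a positive proportion of all arithmetic progressions of any fixed length whose common difference lies in $\{0,1\}^n$. The proof takes place on the Loeb space of a hyperfinite sample. A short section after the introduction assembles it from tools developed in the appendices.
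\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider finite sets $A$ and $J$, and a probability measure $P$ on $A^J$ whose marginals all equal one measure $\pi$ of full support. Sampling $n$ columns independently from $P$ produces a random matrix. Its rows $X^j$, $j\in J$, are correlated random words, each with law $\pi^n$. We ask how likely it is that all the rows lie in one given dense set.

The classical answer of this kind is the counting form of Szemer\'edi's theorem over finite fields. It follows by averaging from work of Furstenberg and Katznelson \cite{FK85}.

\begin{theorem}[Furstenberg and Katznelson]\label{FKthm}
For a prime $p$, an integer $k\le p$ and $\delta>0$, there is $c>0$ such that every $S\subseteq\mathbb{F}_p^n$ of density at least $\delta$ contains $x,x+d,\dots,x+(k-1)d$ for at least $cp^{2n}$ pairs $(x,d)$.
\end{theorem}

Here $P$ is the law of a uniformly random progression in $\mathbb{F}_p$. The conclusion still makes sense when $P$ has no algebraic structure, which led H\k{a}z\l a, Holenstein and Mossel \cite{HHM} to the following notion.

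\begin{definition}
The measure $P$ is \emph{same-set hitting} if for every $\delta>0$ there is $c>0$ such that, for all $n$ and all $S\subseteq A^n$ with $\pi^n(S)\ge\delta$,
\[
\Pb(X^j\in S\text{ for all }j\in J)\ge c .
\]
\end{definition}

The set $S=\{x:x_1=a\}$ shows that a same-set hitting measure must charge the constant column $\bar a=(a,\dots,a)$.

\begin{definition}
A \emph{template} is a probability measure $P$ on $A^J$ with equal marginals such that $P(\bar a)>0$ for every $a\in A$.
\end{definition}

It is proved in \cite{HHM} that a template is same-set hitting if $|J|=2$. The same is proved there for any $J$, provided the maximal correlation between each entry of a column and the remaining entries is less than one. This hypothesis fails as soon as one entry is determined by the others, as it is for arithmetic progressions. Whether it can be dropped was left open. The test case singled out in \cite[Section 4.4]{HHM} is that of progressions with restricted differences, such as $d\in\{0,1\}^n$.

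H\k{a}z\l a \cite{Hazla} settled this test case for sets invariant under all permutations of the coordinates. Friedgut and Regev \cite{FR} proved a removal lemma for two rows, and Lifshitz \cite{Lifshitz} proved removal lemmas for certain patterns with more rows. More recently, Bhangale, Khot, Liu and Minzer \cite{BKM,BKLM} developed inverse theorems for distributions on three rows, and obtained effective bounds for sets without restricted three-term progressions. To the best of our knowledge, the counting problem has remained open for restricted progressions of every length at least four.

Our main result removes every hypothesis on the joint distribution beyond the necessary one.

\begin{mainthm}
Every template is same-set hitting.
\end{mainthm}

Our hyperfinite setting comes from Alam's generalization of the de Finetti--Hewitt--Savage theorem \cite{Alam}. There, a limit over sample sizes is replaced by a single hyperfinite sample and its empirical measure. An exact statement is proved on the resulting Loeb space and then brought back to the standard world. Exceptional events are controlled by first moments, which involve only the marginal law, and this is what frees the result from hypotheses on the joint law. We likewise work with a hyperfinite sample of columns.

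Several other ingredients are borrowed. The induction through compact extensions follows Furstenberg and Katznelson \cite{FK78}, with almost periodic functions in the form used by Tao \cite{Tao}. Relative independence of algebras attached to partitions of the alphabet appears in Austin's proof of the density Hales--Jewett theorem \cite{Austin}. The sources of our colouring and Gaussian arguments are given in Appendices \ref{AppColour} and \ref{AppStable}.

\subsection{Building intuition for the proof}
The density Hales--Jewett theorem \cite{FK91} finds a restricted progression in every dense set, but it does not control the size of the support of $d$. A typical $d\in\{0,1\}^n$ has support of size about $n/2$. The difficulty is therefore to find configurations with a \emph{prescribed empirical measure} of columns.

In a sample of infinite length $N$, this empirical measure is almost surely infinitely close to $P$. The question becomes whether a certain event is Loeb null. We can also resample a standard fraction $t$ of the letters and let $t$ tend to zero. The limit is a genuine conditional expectation, and it separates three kinds of behaviour.

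\begin{enumerate}[(i)]
\item Some sets, such as a majority, survive a little noise. They are described by Gaussian variables and finitely many letters.
\item Some sets, such as a parity, change under noise in a way that a bounded amount of data predicts. We colour the rows by these data and apply a Ramsey theorem with a prescribed empirical measure.
\item Some sets depend in an arbitrary way on a coarse view of the word, such as the set of positions of one letter. Rows with different views then behave independently. Rows with the same view are handled as in (i).
\end{enumerate}

An induction on the number of letters that a view distinguishes shows that these three kinds account for everything.

\section{Our generalization of the same-set hitting theorem}\label{MainSection}

We work in a saturated nonstandard extension; see \cite{Alam,Albeverio} for background. We use two basic facts about Loeb measure \cite{Loeb}. A bounded measurable function is almost everywhere the standard part of a bounded internal function. Taking standard parts commutes with integration for internal functions with a finite second moment. Thus internal measure-preserving maps and Markov operators act on the Loeb $L^2$ spaces. We omit standard parts from the notation, and all sigma algebras are complete.

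An \emph{alphabet} is a standard finite probability space $(A,\pi)$ of full support. Alphabets and templates are \emph{rational} if their probabilities are. Let $\Delta$ be the law of $\bar a$ for $a\sim\pi$, and put
\[
P_\theta=\theta\Delta+(1-\theta)P .
\]
For all small $\theta>0$, a template $P$ equals $P'_\theta$ for another template $P'$.

Fix an infinite integer $N$. A \emph{parameter space} is a hyperfinite probability space $\Xi$. Our functions live on the Loeb space of $\Xi\times A^N$, with points $(\xi,x)$, and we usually suppress $\xi$. Given a template, the rows $X^j\in A^N$ are sampled independently of $\xi$, and all rows share the same $\xi$.

\begin{definition}
A sub-sigma algebra $\cF$ of this Loeb space is \emph{hitting for $P$} if $\Pb(X^j\in S\text{ for all }j)>0$ for every $S\in\cF$ of positive measure. It is \emph{hitting} if this holds for all rational templates with marginal $\pi$. It is a \emph{factor} if, for every template, every row $j$ and every bounded $f$,
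\begin{equation}\label{factor}
\E\big[f(X^j)\,\big|\,\cF(X^i),\ i\in J\big]=\E[f\mid\cF](X^j).
\end{equation}
Here $\cF(X^i)$ is the pullback of $\cF$ by the $i$th row.
\end{definition}

Equivalently, $\cF$ is a factor if $\E[h(X^j)\prod_i y_i(X^i)]=0$ whenever $h\perp L^2(\cF)$ is bounded and the $y_i$ are bounded and $\cF$-measurable.

\begin{lemma}\label{limit}
Let a directed family of sigma algebras generate $\cF_\infty$. Suppose each member is hitting for $P$ and satisfies \eqref{factor} for $P$ and all $\cF_\infty$-measurable $f$. Then $\cF_\infty$ is hitting for $P$.
\end{lemma}

\begin{proof}
Let $S\in\cF_\infty$ have positive measure. For some member $\cF$, the set $B=\{\Pb(S\mid\cF)>1-1/(2|J|)\}$ has positive measure. By \eqref{factor} and the union bound, the probability that all rows lie in $S$ is at least half the probability that all rows lie in $B$.
\end{proof}

Let $E$ be an equivalence relation on $A$, and let $t\in(0,1)$ be standard. The noise operator $T_t^E$ resamples each letter of $x$, independently with probability $t$, from $\pi$ conditioned on its class. Its internal eigenvalues are $(1-t)^d$, on eigenspaces that do not depend on $t$. Hence $T_t^E$ increases as $t\downarrow0$, and $\|T_s^ET_t^E-T_t^E\|\to0$ as $s\downarrow0$. The strong limit is a self-adjoint Markov idempotent, so it is the conditional expectation onto a sigma algebra $\cZ_E$.

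The ranges of the $T_t^E$ together span a dense subspace of $L^2(\cZ_E)$. A function $f$ is $\cZ_E$-measurable exactly when $\langle f,T_t^Ef\rangle\to\|f\|_2^2$.

\begin{definition}
Let $\lambda\in\Lambda^N$ consist of independent \emph{labels} from an alphabet $\Lambda$. A bounded internal function $g(\xi,\lambda,x)$ \emph{confuses} two letters $a,b$ if there is a label such that $g$ is unchanged whenever $a$ is replaced by $b$ at a position carrying that label. The confused pairs form a graph on $A$, and its number of components is the \emph{rank} of $g$.

For $q\ge1$, a \emph{$q$-dual} is a function
\[
y(\xi,x)=\E_\lambda\prod_{i=1}^s g_i(\xi,\lambda,x),
\]
where $s$ is standard and each $g_i$ has rank at most $q$. A $0$-dual is a bounded internal function of $\xi$ alone. Let $\cY_q$ be the sigma algebra generated by the $q$-duals, and put
\[
\cB_q=\cY_{q-1}\vee\bigvee\{\cZ_E: E\text{ has exactly }q\text{ classes}\}.
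\]
\end{definition}

The next two results are proved in Appendices \ref{AppTwin} and \ref{AppCompact}. In both, ``always'' means for every rational alphabet and every parameter space.

\begin{theorem}\label{twin}
Let $q\ge1$. If $\cY_{q-1}$ is always hitting, then so is $\cB_q$.
\end{theorem}

\begin{theorem}\label{compact}
Let $q\ge1$. If $\cB_q$ is always hitting, then so is $\cY_q$.
\end{theorem}

\begin{theorem}\label{main}
Every template is same-set hitting.
\end{theorem}

\begin{proof}
The algebra $\cY_0$ is hitting because the rows share their parameter. By Theorems \ref{twin} and \ref{compact}, every $\cB_q$ is hitting. If $E$ is equality, then $T^E_t$ is the identity. So $\cB_{|A|}$ is the whole Loeb sigma algebra.

Let $P$ be rational, and suppose it is not same-set hitting. Then there are $\delta>0$ and sets $S_k\subseteq A^{n_k}$ of measure at least $\delta$ that contain all rows with probability less than $1/k$. Writing $P=P'_\theta$ shows that this probability is at least $\delta\theta^{n_k}$, so $n_k\to\infty$. Take $k$ infinite and $N=n_k$. The set $S_k$ contradicts the first paragraph.

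Now let $P$ be arbitrary. The measures with equal marginals whose support is contained in that of $P$ form a rational polytope, with $P$ in its relative interior. Hence $P$ is a convex combination of rational templates $P_1,\dots,P_m$. Condition on which $P_i$ produces each column. With probability at least $\delta/2$, the set $S$ keeps measure at least $\delta/2$. It remains to treat a product of powers of the $P_i$, uniformly in the exponents.

Consider two factors with constants $c_1(\cdot)$ and $c_2(\cdot)$, and a set $S$ of measure $\delta$ in the product. For a set of second coordinates $z$ of measure at least $\delta/2$, the section of $S$ at $z$ has measure at least $\delta/2$. Sample the rows $X_1^j$ of the first factor. The set $\{z:(X_1^j,z)\in S\text{ for all }j\}$ then has expected measure at least $2\delta'$, where $\delta'=c_1(\delta/2)\delta/4$. So all rows of the product lie in $S$ with probability at least $\delta'c_2(\delta')$. Induction on $m$ finishes the proof.
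\end{proof}

\begin{corollary}\label{AP}
Let $G$ be a finite abelian group, let $0\in D\subseteq G$, and let $k\ge1$ and $\delta>0$. There is $c>0$ such that every $S\subseteq G^n$ of density at least $\delta$ contains $x,x+d,\dots,x+(k-1)d$ for at least $c|G|^n|D|^n$ pairs $(x,d)\in G^n\times D^n$.
\end{corollary}

\begin{proof}
For independent uniform $x\in G$ and $d\in D$, the law of $(x+jd)_{0\le j<k}$ is a template.
\end{proof}

\section{Summary and concluding remarks}

Among measures with equal marginals of full support, same-set hitting is equivalent to positivity on the constant columns. This contains Theorem \ref{FKthm} and its multidimensional versions over finite fields. It also contains the qualitative forms of the hitting theorems of \cite{HHM,Hazla}.

The proof gives no explicit value of $c$, whereas \cite{HHM} gives explicit bounds in the cases it covers. Finding effective bounds in Corollary \ref{AP} for $k\ge4$ is a natural next problem. Another is a removal lemma for arbitrary templates, extending those of \cite{FR,Lifshitz}.

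\appendix

\section{On colourings and prescribed empirical measures}\label{AppColour}

This appendix is entirely standard. The \emph{type} of a $J$-tuple of words of equal length is the empirical measure of its columns. A rational probability measure $\nu$ on $A^J$ is \emph{$r$-Ramsey} if, for some $n$, every $r$-colouring of $A^n$ has a monochromatic $J$-tuple of type $\nu$.

\begin{theorem}\label{colour}
Every rational template is $r$-Ramsey for every $r$.
\end{theorem}

We first prove this with an excess of constant columns, and then remove the excess. The first step, Proposition \ref{lines}, is the Hales--Jewett statement for groups proposed by Leader, Russell and Walters \cite{LRW}. Its geometric consequence, that subtransitive sets are Euclidean Ramsey, is proved in \cite{OpenAI}. To our knowledge, that work is also the source of the plan of realizing free group identities through a minimal idempotent and fixing the scale by words of several lengths. The second step is a version of the Ne\v{s}et\v{r}il--R\"odl partite construction \cite{NR}. We give complete proofs, and claim no priority for these colouring statements.

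\subsection{Identities in a free group}
Let $G$ be a nontrivial finite group, and let $F$ be the free group on symbols $[x]$, $x\in G$. Let $\Phi$ be the free product of $F$ with the free group on symbols $c_x$, $x\in G$. Let $\Phi^+$ be the submonoid generated by $F$ and the $c_x$.

Define homomorphisms $\rho_g\colon\Phi\to F$, equal to the identity on $F$, by $\rho_g(c_x)=[gx]$. Let $\deg\colon\Phi\to\mathbb{Z}$ be the total exponent of the $c_x$. Write $u\equiv v$ if $\rho_g(u)=\rho_g(v)$ for all $g$. The group $G$ acts on $\Phi$ by fixing $F$ and setting $h\cdot c_x=c_{hx}$, so that $\rho_g(h\cdot u)=\rho_{gh}(u)$.

\begin{lemma}\label{relation}
There is $w\in\Phi$ with $w\equiv1$ and $\deg w\ne0$.
\end{lemma}

\begin{proof}
For a normal subgroup $M$ of $F$, put $\Phi_M=\bigcap_g\rho_g^{-1}(M)$. Call $M$ \emph{attainable} if $\Phi_M$ contains an element of nonzero degree. Clearly $F$ is attainable.

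If $M$ is attainable, then so is $[M,M]$. Indeed, let $w\in\Phi_M$ have nonzero degree, and put $w'=\prod_hh\cdot w$. Modulo $[M,M]$, the element $\rho_g(w')=\prod_h\rho_{gh}(w)$ does not depend on $g$. So $w'\rho_1(w')^{-1}$ lies in $\Phi_{[M,M]}$, and it has degree $|G|\deg w$.

For an equivalence relation $E$ on $G$, let $M_E$ be the normal closure of the elements $[x][y]^{-1}$ with $xEy$. List all equivalence relations, coarser ones first. Suppose that the intersection $M$ of the groups $M_{E'}$ with $E'$ preceding $E$ is attainable. We show that $M\cap M_E$ is attainable. This suffices, since the last $M_E$ is trivial.

Write $g\sim h$ if $gx\,E\,hx$ for all $x$. In that case $\rho_g$ and $\rho_h$ agree modulo $M_E$. If $g\not\sim h$, choose $x$ with $gx$ and $hx$ inequivalent. The normal subgroup $\rho_g(\ker\rho_h)$ contains $\rho_g(c_x[hx]^{-1})=[gx][hx]^{-1}$. Hence $\rho_g(\ker\rho_h)M_E$ contains $M_{E'}$ for a strictly coarser $E'$, and so it contains $M$.

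Let $h_1,\dots,h_s$ be the elements with $h_i\not\sim g$, and form the iterated commutator subgroup
\[
B_g=[\cdots[[\Phi_M,\Phi],\ker\rho_{h_1}],\dots,\ker\rho_{h_s}].
\]
It lies in $\Phi_M$, in $\ker\deg$ and in each $\ker\rho_{h_i}$. Also $\rho_g(B_g)M_E$ contains the $(s+2)$th term of the lower central series of $M$, and therefore the derived subgroup $M^{(|G|)}$.

By the second paragraph, some $w\in\Phi_{M^{(|G|)}}$ has nonzero degree. For one $g$ in each $\sim$-class, choose $b_g\in B_g$ with $\rho_g(wb_g)\in M_E$. Then $w\prod_gb_g$ lies in $\Phi_{M\cap M_E}$ and has the same degree as $w$.
\end{proof}

\begin{lemma}\label{lengths}
For every $L$ there are $d\ge1$ and $p_1\equiv\dots\equiv p_L$ in $\Phi^+$ with $\deg p_k=d/k$.
\end{lemma}

\begin{proof}
Let $u,v\in\Phi^+$. Replacing $(u,v)$ by $(uzv,vzu)$ with $z=\rho_g(u)^{-1}$ equalizes the degrees and the images under $\rho_g$. It also preserves any earlier equality of images. Doing this for each $g$ gives $u',v'\in\Phi^+$ such that $uu'\equiv vv'$, with equal degrees.

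Thus $v^{-1}u$ can be replaced by $v'u'^{-1}$ without changing the degree or any $\rho_g$. It follows that every element of $\Phi$ can be replaced by one of the form $uv^{-1}$. Apply this to the element of Lemma \ref{relation}. After multiplying by $c_1$ and possibly exchanging $u$ and $v$, we get $u\equiv v$ in $\Phi^+$ of degrees $0<a<b$.

For $p\in\Phi^+$, define an endomorphism $s_p$ of $\Phi$ by $[x]\mapsto\rho_x(p)$ and $c_x\mapsto x\cdot p$. It preserves $\Phi^+$, multiplies degrees by $\deg p$, and satisfies $\rho_gs_p=s_p\rho_g$. Its restriction to $F$ depends only on the $\equiv$-class of $p$. Hence $s_u(u)\equiv s_v(v)$, with degrees $a^2$ and $b^2$. By iterating, we may assume $b\ge La$.

Put $t=L!(b-a)$ and $d=Lta$. The elements $u^{t-i}v^i$, $0\le i\le t$, are equivalent. Their degrees $ta+i(b-a)$ include $d/k$ for every $k\le L$.
\end{proof}

\begin{proposition}\label{lines}
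For every $r$ there are $n,d\ge1$ with the following property. Every $r$-colouring of $G^n$ has a monochromatic $G$-indexed tuple in which exactly $d$ columns have the form $(gx)_{g\in G}$, and all other columns are constant.
\end{proposition}

\begin{proof}
By the Hales--Jewett theorem \cite{HJ}, choose $L$ such that every $r$-colouring of $G^L$ has a monochromatic combinatorial line. Take $d$ and $p_k$ from Lemma \ref{lengths}. It suffices to treat a colouring $\chi$ of the free semigroup $G^+$ of all nonempty words, because bad colourings for all $n$ could be combined into one.

We use three facts about semigroups of ultrafilters \cite{HS}. The semigroup $\beta G^+$ has a minimal idempotent $e$. The set $H=e(\beta G^+)e$ is a group with identity $e$. Homomorphisms of semigroups extend to homomorphisms of their ultrafilter semigroups.

Let $\tau\colon F\to H$ be the homomorphism with $\tau[x]=exe$. Give each ultrafilter the colour of the class it contains. Colour $(x_1,\dots,x_L)\in G^L$ by the colour of $\tau(\rho_{x_1}(p_1)\cdots\rho_{x_L}(p_1))$, and take a monochromatic line. Suppose it has $k$ variable positions. Put $p_k$ at those positions and $\rho_{x_i}(p_1)$ at the others. The product is an element
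\[
w=z_0c_{y_1}z_1\cdots c_{y_d}z_d,\qquad z_i\in F,
\]
of degree exactly $d$, and all the $\tau\rho_g(w)$ have the same colour.

Now regard $c_y$ as the column $(gy)_g$. Let $\iota$ send a word to the corresponding word of constant columns. The ultrafilter $\iota\tau(z_0)\,c_{y_1}\,\iota\tau(z_1)\cdots c_{y_d}\,\iota\tau(z_d)$ contains the set of matrices of the required form. Its image under the $g$th row map is $\tau\rho_g(w)$. So for each $g$ it also contains the set of matrices whose $g$th row has the common colour. These finitely many sets intersect.
\end{proof}

\subsection{Removing the excess of constant columns}
Fix a finite set $T$ and $w\in(0,1)$. An \emph{$n$-placement} of $K\subseteq T$ is a family $(x_t)_{t\in K}$ of disjoint subsets of $[n]$, each of size greater than $wn$. We view it as a subset of
\[
V_n=\{(t,x):t\in T,\ x\subseteq[n],\ |x|>wn\}.
\]

\begin{lemma}\label{partite}
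Fix $n$, $r$ and $K$ with $w|K|<1$. For all large $n'$ and every $r$-colouring of the $n'$-placements of $K$, there is a map $\phi\colon V_n\to V_{n'}$ that preserves first coordinates, sends all placements to placements, and sends all placements of $K$ into one colour class.
\end{lemma}

\begin{proof}
We may assume $K\ne\emptyset$. Join two elements of $V_n$ if they form a placement. For uniform $i\in[n]$, the set $\{(t,x):i\in x\}$ is independent in this graph, and it contains each vertex with probability greater than $w$. Mix in a little of the uniform law on independent sets, and then delete vertices at random. This gives a law of full support on independent sets under which every vertex has the same probability $w'$, with $w<w'<1/|K|$.

Sample $I_1,\dots,I_{n'}$ independently from this law. For $v=(t,x)$, put $\phi(v)=(t,\{i:v\in I_i\})$. With probability tending to one, $\phi$ maps into $V_{n'}$ and preserves placements. The image of a placement of $K$ has a law $\kappa$ that depends only on $w'$ and $n'$. For large $n'$, some colour class $S$ has $\kappa(S)\ge1/(2r)$.

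From now on consider only the vertices over $K$. Let $\mathcal{M}$ be the set of laws on their independent sets that give every vertex probability $w'$. Call such a law \emph{good} if it sends all placements of $K$ into $S$ with probability bounded below, uniformly in $n'$ and in sets $S$ with $\kappa(S)\ge1/(2r)$. It suffices to show that every law of full support in $\mathcal{M}$ is good.

\emph{One good law.} Start with a single vertex over each $t\in K$, at most one of which is present. For each $t$ in turn, replace its vertex by the required number of copies, conditionally independent given all other vertices. By Jensen's inequality, all transversals are sent into $S$ with probability at least a fixed power of $\kappa(S)$. So the resulting law is good. Since $w'|K|<1$, its support consists of all sets lying over a single $t$, including the empty set.

\emph{Moves that preserve goodness.} Let $I$ be independent, and let $u,v\in I$ be distinct. Let $\nu'$ be uniform on $\{I,I-u,I-v,I-u-v\}$. Let $\nu$ be uniform on either $\{I,I-u-v\}$ or $\{I-u,I-v\}$. We claim that if $(1-\theta)Q+\theta\nu$ is good, where $Q$ is a probability measure, then so is $(1-\theta)Q+\theta\nu'$.

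Condition on the samples drawn from $Q$ and on their indices. No placement contains both $u$ and $v$. So the desired event is the intersection of an event about $\phi(u)$ with an event about $\phi(v)$. Under $\nu'$ these two events become independent and keep their probabilities. The new conditional probability is thus at least the square of the old one, and Jensen's inequality proves the claim.

Small moves of this kind add the missing independent sets to the support, in order of size. So some law of full support is good. From a law of full support we can move a short distance in each of the directions
\[
\pm(\delta_I-\delta_{I-u}-\delta_{I-v}+\delta_{I-u-v}).
\]
These directions span all differences of elements of $\mathcal{M}$. Indeed, they can be used to clear the sets of size at least two, largest first, and the constraints force what remains to vanish. The admissible step size is bounded below along the segment between two laws of full support. Hence finitely many moves lead from one to the other.
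\end{proof}

\begin{lemma}\label{waste}
Let $\nu$ be $r$-Ramsey, and let $o\in A$. Let $\nu'$ be a rational probability measure with $\nu'(\bar o)>0$ that equals $\gamma\nu$ off $\bar o$, for some $\gamma>0$. Then $\nu'$ is $r$-Ramsey.
\end{lemma}

\begin{proof}
We may assume $\nu(\bar o)<1$. Let length $m$ witness that $\nu$ is $r$-Ramsey, and put $T=[m]$ and $w=\gamma/m$. Let $Y$ be the set of words that occur in tuples of type $\nu$. For $y\in Y$, put $K_y=\{t:y_t\ne o\}$. For a tuple $C$ of type $\nu$, let $K_C$ be the union of the sets $K_y$ over its rows. Then $w|K_C|=1-\nu'(\bar o)<1$, so for some $n_0$ every $K_C$ has an $n_0$-placement.

Starting from $n_0$, apply Lemma \ref{partite} once for each $y\in Y$, ending at an $n$ for which $wn$ is an integer. For each $(t,x)\in V_n$, fix a subset of $x$ of size exactly $wn$. A placement of $K_y$ then defines a word of length $n$, with the letter $y_t$ on the chosen subset of $x_t$ and $o$ elsewhere. So an $r$-colouring of $A^n$ colours the placements of each $K_y$.

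Choose the maps of Lemma \ref{partite} in reverse order and compose them. We obtain a placement-preserving map $\phi\colon V_{n_0}\to V_n$ under which the colour of a placement of $K_y$ depends only on $y$. This colours $Y$, so some tuple $C$ of type $\nu$ is monochromatic. The image of a placement of $K_C$ yields a monochromatic tuple in $A^n$. In it, each column of $C$ other than $\bar o$ is repeated $wn$ times, and the remaining columns are $\bar o$. Its type is $\nu'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{colour}]
Choose words $M_j\in A^m$, with $m\ge2$, that form a tuple of type $P$. Since the marginals are equal, $M_j=M\circ\sigma_j$ for one word $M$ and permutations $\sigma_j\in G=S_m$. Replace each letter $h\in G$ by the word $M\circ h$, and apply Proposition \ref{lines}. In the rows $\sigma_j$, a column $(gx)_g$ becomes the tuple $(M_j\circ x)_j$, which has type $P$. Hence $(d/n)P+(1-d/n)\Delta$ is $r$-Ramsey. Now apply Lemma \ref{waste} once for each letter to remove its excess.
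\end{proof}

\section{On noise-stable sets of hyperfinite words}\label{AppStable}

In this appendix there is no parameter, and $N$ is any infinite integer. Write $\cZ$ for $\cZ_E$ when $E$ has a single class.

\begin{theorem}\label{stable}
The algebra $\cZ$ is hitting for every template.
\end{theorem}

The two lemmas below are Loeb space versions of known principles. These are the contraction criterion for Gaussian limits \cite{NP}, the invariance principle \cite{MOO}, and the decomposition of polynomials of De and Servedio \cite{DS}.

Let $\phi_1,\dots,\phi_{|A|-1}$ be an orthonormal basis of the mean-zero functions on $A$, and put $I=[N]\times[|A|-1]$. A \emph{kernel} of standard degree $d\ge1$ is an internal symmetric function $\kappa$ on $I^d$ that has finite $\ell^2$ norm and vanishes when two positions coincide. It defines the polynomial
\[
p_\kappa(x)=\sum\kappa\big((t_1,a_1),\dots,(t_d,a_d)\big)\,\phi_{a_1}(x_{t_1})\cdots\phi_{a_d}(x_{t_d}).
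\]

A kernel of degree one is \emph{diffuse} if all its entries are infinitesimal. A kernel of degree $d\ge2$ is \emph{diffuse} if, for every $0<s<d$, it has infinitesimal operator norm as an $I^s\times I^{d-s}$ matrix. In either case, fixing one index leaves an array of infinitesimal $\ell^2$ norm.

\begin{lemma}\label{wick}
All the $p_\kappa(X^j)$ have finite moments of every standard order. Those with diffuse kernels are jointly centred Gaussian, and are independent of any finitely many columns.
\end{lemma}

\begin{proof}
Expand a mixed moment by the moment--cumulant formula. Since the columns are independent and the $\phi_a$ are centred, the result is a standard finite linear combination of sums $\sum\prod_\alpha\kappa_\alpha$. In each such sum the basis indices are fixed. Every position variable runs over $[N]$ and occurs in at least two kernels, at most once in each.Repeated use of Cauchy--Schwarz bounds any sum of this form by $\prod_\alpha\|\kappa_\alpha\|_2$. So the internal moments are finite, and their standard parts are the Loeb moments.

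Suppose the kernels are diffuse. If a variable $t$ occurs in three of them, apply the bound with $t$ fixed. Then use
\[
\sum_t\|\kappa_1(t,\cdot)\|_2\|\kappa_2(t,\cdot)\|_2\|\kappa_3(t,\cdot)\|_2\le\max_t\|\kappa_1(t,\cdot)\|_2\,\|\kappa_2\|_2\|\kappa_3\|_2\approx0 .
\]
Otherwise every variable occurs exactly twice. If a kernel shares a nonempty proper subset of its variables with another kernel, sum over those variables first. The resulting array has infinitesimal $\ell^2$ norm, so the whole sum is infinitesimal.

The remaining terms match the kernels in pairs. They give Wick's formula, which determines the Gaussian law. Finally, deleting finitely many positions from a diffuse kernel changes it infinitesimally.
\end{proof}

\begin{lemma}\label{generate}
The algebra $\cZ$ is contained in the sigma algebra $\mathcal{G}$ generated by the single letters $x_t$ and the $p_\kappa$ with $\kappa$ diffuse.
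\end{lemma}

\begin{proof}
Noise multiplies the part of degree $d$ by $(1-t)^d$. So it suffices to show, by induction on $d$, that each $p_\kappa$ is $\mathcal{G}$-measurable. Kernels of degree $d$, modulo those of infinitesimal norm, form a Hilbert space. On it, $\kappa\mapsto p_\kappa$ is $\sqrt{d!}$ times an isometry.

For $d=1$, the diffuse kernels are the orthogonal complement of the coordinate vectors. For $d\ge2$, they are the orthogonal complement of the kernels obtained from products $\kappa'\otimes\kappa''$ of lower degree by symmetrizing and deleting coincidences. The polynomial of such a kernel is $p_{\kappa'}p_{\kappa''}$ minus terms of degree less than $d$. These terms have finite norm by Lemma \ref{wick}, so the inductive hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Fix a template $P$, and put $C^{ij}_{ab}=\E[\phi_a(X^i_1)\phi_b(X^j_1)]$. For kernels of the same degree $d$,
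\[
\E[p_\kappa(X^i)p_{\kappa'}(X^j)]=d!\,\langle\kappa,(C^{ij})^{\otimes d}\kappa'\rangle ,
\]
and polynomials of different degrees are uncorrelated. The operators $(C^{ij})^{\otimes d}$ act only on basis indices. So they generate a finite-dimensional algebra and preserve diffuseness. Any finitely many diffuse kernels therefore lie in a finite-dimensional space $V$ of diffuse kernels that is graded by degree and invariant under these operators.

For such a $V$ and a finite $T\subseteq[N]$, let $\cF_{V,T}$ be generated by $x|_T$ and the $p_\kappa$ with $\kappa\in V$. These algebras form a directed family generating $\mathcal{G}$. By Lemma \ref{wick}, the letters outside $T$ and the diffuse polynomials with kernels orthogonal to $V$ are jointly independent of $\bigvee_i\cF_{V,T}(X^i)$. This gives \eqref{factor} for $\mathcal{G}$-measurable $f$. By Lemmas \ref{limit} and \ref{generate}, it remains to show that $\cF_{V,T}$ is hitting for $P$.

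With positive probability, all rows take any prescribed common value on $T$. This event is independent of the Gaussian vectors $G^j\in\mathbb{R}^{\dim V}$ given by a basis of $V$ in the rows $X^j$. So we need only show that all the $G^j$ lie in a given set $B$ of positive Lebesgue measure with positive probability.

Write $P=P'_\theta$, and reveal which columns come from $\Delta$. The terms of $p_\kappa(X^j)$ that use only those columns do not depend on $j$. They are uncorrelated with the other terms and carry a fraction $\theta^d$ of the variance. Comparing covariances shows that $(G^j)_j$ has the law of $(Z+Z^j)_j$. Here $Z$ is a nondegenerate Gaussian vector, and $(Z^j)_j$ is an independent centred Gaussian family.

The function $(z^j)_j\mapsto\Pb(Z+z^j\in B\text{ for all }j)$ is continuous, by continuity of translation in $L^1$, and it is positive at $0$. Every neighbourhood of $0$ contains $(Z^j)_j$ with positive probability.
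\end{proof}

\section{On dual functions and conditional independence}\label{AppDual}

A \emph{letter map} is a measure-preserving map $\psi\colon\Sigma\to A$ of alphabets, applied to words position by position. Write $\psi_*$ for the adjoint of $f\mapsto f\circ\psi$. A \emph{random section} $\sigma\colon A\to\Sigma$ chooses each $\sigma(a)$ independently from the conditional law on $\psi^{-1}(a)$. Using an independent section at each position, we have $\psi_*f(x)=\E_\sigma f(\sigma(x))$.

\begin{lemma}\label{functor}
Let $\psi\colon\Sigma\to A$ be a letter map, and let $E$ be an equivalence relation on $A$.
\begin{enumerate}[(i)]
\item The $q$-duals span a dense subspace of $L^2(\cY_q)$.
\item Pullback by $\psi$ and the map $\psi_*$ both preserve $\cY_q$-measurability. Consequently $\E[f\circ\psi\mid\cY_q]=\E[f\mid\cY_q]\circ\psi$.
\item If $y=\E_\lambda\prod g_i$, then $T^E_ty$ has a representation of the same form in which the $i$th factor confuses all pairs confused by $g_i$ and all $E$-equivalent pairs.
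\item Conditional expectation onto $\cY_q$ preserves $\cZ_E$-measurability. If $E$ has at most $q$ classes, then $\cZ_E\subseteq\cY_q$.
\item The pullback of $\cZ_E$ is contained in $\cZ_{\psi^{-1}E}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Using independent labels, a product of $q$-duals is a $q$-dual.

(ii) Pullback does not change ranks. For $\psi_*$, adjoin the random section to the labels. Suppose $g_i$ confuses $\alpha$ and $\beta$, with $\psi\alpha\ne\psi\beta$. Then the new factor confuses $\psi\alpha$ and $\psi\beta$, by means of a section through $\alpha$ and $\beta$. So ranks do not increase.

(iii) Adjoin a label that either says ``keep'' or specifies a new letter for each class.

(iv) By (iii), the self-adjoint operator $T_t^E$ preserves $L^2(\cY_q)$, so it commutes with the projection onto that space. If $E$ has at most $q$ classes, (iii) also shows that $T_t^Eg$ is a $q$-dual for every bounded internal $g$.

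(v) Noise for $\psi^{-1}E$ is carried by $\psi$ to noise for $E$.
\end{proof}

\begin{lemma}\label{independence}
Let $E_1,\dots,E_m$ be distinct equivalence relations on $\Sigma$, each with exactly $q$ classes. Let $f_i$ be bounded and $\cZ_{E_i}$-measurable, and let $y$ be bounded and $\cY_{q-1}$-measurable. If $\E[f_1\mid\cY_{q-1}]=0$, then
\[
\E[yf_1\cdots f_m]=0 .
\]
This remains true after inserting any bounded factor $h\circ\psi$, provided some fibre of the letter map $\psi$ meets two classes of $E_1$. In particular, the $\cZ_{E_i}$ are conditionally independent given $\cY_{q-1}$.
\end{lemma}

\begin{proof}
We may assume that $y$ is a $(q-1)$-dual and that all functions are internal. The expectation is the limit as $t\downarrow0$ of
\[
\Big\langle f_1,\ T_t^{E_1}\Big(y\cdot(h\circ\psi)\cdot\prod_{i>1}T_t^{E_i}f_i\Big)\Big\rangle .
\]
Apply Lemma \ref{functor}(iii). The factor coming from $f_i$ confuses the pairs of both $E_1$ and $E_i$, so it has rank less than $q$. The same holds for the factor coming from $h$, if it is present. Hence the second argument is a $(q-1)$-dual, and the inner product vanishes.

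For the last assertion, split each $f_i$ into $\E[f_i\mid\cY_{q-1}]$ and a remainder. Both parts are $\cZ_{E_i}$-measurable by Lemma \ref{functor}(iv).
\end{proof}

\begin{lemma}\label{basefactor}
The algebra $\cB_q$ is a factor.
\end{lemma}

\begin{proof}
Regard the support $\Sigma$ of a template as an alphabet, and let $\psi\colon\Sigma\to A$ be one row. Every row pulls $\cB_q$ on $A$ back into $\cB_q$ on $\Sigma$. So let $h$ be bounded, internal and orthogonal to $\cB_q$ on $A$. It suffices to show that
\[
\E\Big[(h\circ\psi)\,y\prod_Ef_E\Big]=0 .
\]
Here $y$ is a $(q-1)$-dual on $\Sigma$, the $E$ are distinct relations with $q$ classes, and $f_E$ is bounded and $\cZ_E$-measurable. By splitting as above, we may assume that each $f_E$ is orthogonal to $\cY_{q-1}$. By Lemma \ref{independence}, we may then assume that each $E$ equals $\psi^{-1}E_0$ for a relation $E_0$ on $A$.

Let $K$ be the relation whose classes are the fibres of $\psi$. Tensor powers preserve the order of positive semidefinite operators, so $T_t^K\ge T_t^E$. Thus $h\circ\psi$ and all the $f_E$ are $\cZ_K$-measurable. It therefore suffices to treat $T_t^Ky$ in place of $y$.

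Write the $\Sigma$-word as $\sigma(x)$, and adjoin the sequence $\sigma$ of sections to the parameter. Then $(T_t^Ky)(\sigma(x))$ is a $(q-1)$-dual on $A$. This follows as in Lemma \ref{functor}(ii), with a label that either says ``keep'' or supplies a fresh section.

Also $f_E(\sigma(x))$ is $\cZ_{E_0}$-measurable. Indeed, $E_0$-noise on $x$ induces the operator $(1-t)\mathrm{Id}+tM$ at each position of the $\Sigma$-word. Here $M$ is the compression to $L^2(\Sigma)$ of conditional expectation given the section and the class. It dominates conditional expectation given the class alone. So the induced operator on words dominates $T_t^E$.

The function multiplying $h$ is thus $\cB_q$-measurable for the enlarged parameter. It can be approximated by linear combinations of products of a $(q-1)$-dual and functions $T_s^{E'}g$, where $E'$ has $q$ classes and $g$ is bounded and internal. For each fixed $\sigma$, such a product is $\cB_q$-measurable for the original parameter. So its internal inner product with $h$ is infinitesimal. Averaging over $\sigma$ finishes the proof.
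\end{proof}

\section{A proof of Theorem \ref{twin} using hyperfinite empirical measures}\label{AppTwin}

Fix an equivalence relation $E$ on $A$. The \emph{view} of a word is its sequence of $E$-classes. Let $W_m$ be the set of words of length $m$ with empirical measure $\pi$. Distances between words are normalized Hamming distances.

\begin{lemma}\label{field}
Let $P$ be a rational template, let $a>0$, and let $\epsilon_1,\epsilon_2,\ldots>0$. There is $m$, with $mP$ integer-valued, for which no random subset $\Theta$ of $W_m$ has all the following properties.
\begin{enumerate}[(a)]
\item Each word belongs to $\Theta$ with probability at least $a$.
\item If $k\le m$, and $w,w'$ have the same view and distance at most $\epsilon_k$, then $\Pb(\one_\Theta(w)\ne\one_\Theta(w'))\le2^{2-k}$.
\item The restrictions of $\Theta$ to different views are independent.
\item Almost surely $\Theta$ contains no $J$-tuple of type $P$.
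\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise transfer gives such a $\Theta$ for an infinite $m$. For a tuple $U$ of words, let $\vartheta(U)$ be the internal probability that $\Theta$ contains them all. By (b), $\vartheta$ changes infinitesimally when the words move infinitesimally within their views.

Let $X$ be uniform among the tuples of type $P$. Partition $J$ into classes of rows with equal views; this partition depends only on $P$. By (c) and (d), the product of $\vartheta(X^C)$ over the classes $C$ is zero. We obtain a contradiction by showing that each $\vartheta(X^C)$ vanishes with infinitesimal probability.

Fix a class $C$, and condition on its view $v$. Let $U$ be a $C$-tuple with independent columns, drawn from the marginal of $P$ on $C$ conditioned on $v$. By the law of large numbers, its type is infinitely close to that of $X^C$. Correcting a random infinitesimal fraction of its columns couples $U$ with $X^C$ at infinitesimal distance, almost surely.

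Since $\pi$ is rational, the positions can be split into groups of one standard size, each with the same class counts. With these groups as letters, $U$ is a hyperfinite sample from a standard template.

For a word $x$ with view $v$, let $\hat x$ be a nearest word of $W_m$ with that view. For a row of $U$, the distance from $x$ to $\hat x$ is almost surely at most $m^{-1/3}$. Put $S=\{x:\hat x\in\Theta\}$.

Resample each group with probability $t<\epsilon_k$. By (b), this changes membership in $S$ with probability at most $2^{2-k}$, on average over $\Theta$. The probability of a change is monotone in $t$, so almost surely it tends to zero as $t\downarrow0$. That is, almost surely $S\in\cZ$. By (a), $S$ has positive measure with positive probability. Theorem \ref{stable} now gives a standard $\gamma>0$ with $\E\,\vartheta(\hat U)\ge2\gamma$.

Consider the tuples $U$ with $\vartheta(\hat U)\ge\gamma$ whose rows are within $m^{-1/3}$ of those of $\hat U$. They form an internal set of positive Loeb measure. Apply the bounded differences inequality \cite{McDiarmid} to the distance from this set. It shows that almost every $U$ is infinitely close to the set. Hence $\vartheta(X^C)\ge\gamma/2$ almost surely, as required.
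\end{proof}

\begin{proof}[Proof of Theorem \ref{twin}]
Write $\cY=\cY_{q-1}$. We show by induction on $i$ that $\cY\vee\cZ_{E_1}\vee\dots\vee\cZ_{E_i}$ is hitting, for every rational alphabet and any distinct relations $E_1,\dots,E_i$ with $q$ classes. The case $i=0$ is the hypothesis.

Put $\cF=\cY\vee\bigvee_{l<i}\cZ_{E_l}$ and $E=E_i$. Suppose $S\in\cF\vee\cZ_E$ has positive measure, but contains all rows of some rational template with probability zero. Write that template as $P_\theta$, with $P$ a rational template and $\theta\in(0,1)$ rational. We construct random sets contradicting Lemma \ref{field}.

\emph{Step 1: approximating $S$.} Choose $a>0$ such that $B_0=\{\Pb(S\mid\cF)\ge a\}$ has positive measure. A \emph{$t$-pair} is a letter together with a copy subjected to $E$-noise of rate $t$. The possible $t$-pairs form an alphabet.

We choose decreasing sets $B_k\in\cF$ of positive measure, sets $D_k\in\cZ_E$, and rational $t_k>0$. On words of $t_k$-pairs, put
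\[
G_k=\big\{\Pb\big(\one_{D_k}(x)\ne\one_{D_k}(x')\mid\cY\big)\le2^{-k}\big\}.
\]
The requirement is that
\begin{equation}\label{approx}
\Pb(S\triangle D_k\mid\cF)\le2^{-k}\quad\text{and}\quad\Pb(G_k\mid\xi,x)>0\qquad\text{on }B_k.
\end{equation}

To make these choices, approximate $S$ closely by a set that agrees with a member of $\cZ_E$ on each cell of a finite $\cF$-measurable partition. Markov's inequality gives $D_k$ and a subset of $B_{k-1}$ of positive measure on which the first condition holds. As $t_k\downarrow0$, the measure of $G_k$ tends to one. The function $\Pb(G_k\mid\xi,x)$ is $\cY$-measurable by Lemma \ref{functor}(ii). So we can impose the second condition as well. Put $\epsilon_k=t_k\min\pi$.

\emph{Step 2: a template on a larger alphabet.} Fix a standard $m$ with $mP$ integer-valued. Regard each $w\in W_m$ as a random letter on the uniform space $[m]$.

Suppose $w,w',k$ are as in (b). On a finite extension of $[m]$, there is a random letter $u$ such that both $(w,u)$ and $(w',u)$ are $t_k$-pairs. To see this, note that
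\[
\Pb(w=b\ne w')=\Pb(w'=b\ne w)\le t_k\pi(b)\qquad(b\in A).
\]
So $\{w\ne w'\}$ can be enlarged to an event $Z$ with $\Pb(Z,w=b)=\Pb(Z,w'=b)=t_k\pi(b)$ for all $b$. Let $u$ be a fresh letter from the common class on $Z$, and let $u=w=w'$ elsewhere.

A \emph{star} is a random tuple $(b,b_1,\dots,b_m)$ in which each $(b,b_k)$ is a $t_k$-pair and the \emph{leaves} $b_k$ are independent given the \emph{centre} $b$. Its possible values form a rational alphabet $A^*$. By \eqref{approx}, the set
\[
B^*=\{x\in B_m,\ (x,x_k)\in G_k\text{ for all }k\le m\}
\]
of $A^*$-words has positive measure. By Lemma \ref{functor}, it is measurable with respect to $\cY$ and $i-1$ algebras $\cZ_{E'}$ on $A^*$, where each $E'$ has $q$ classes.

On a finite rational extension of $[m]$, construct one star with centre $w$ for each $w\in W_m$. For each triple $(w,w',k)$ as above, construct two further stars, with centres $w$ and $w'$ and common $k$th leaf $u$. Let $Q$ be the joint law of all these stars. Then $Q_\theta$ is a rational template on $A^*$. By the inductive hypothesis, the event $\Omega_0$ that all its rows lie in $B^*$ has positive probability.

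\emph{Step 3: conditioning.} Let $\Sigma$ be the support of $Q_\theta$. The centres and leaves give letter maps $x_w,x_u\colon\Sigma\to A$. On $\Sigma$-words, put
\[
\cF_\Sigma=\cY\vee\bigvee_{l<i,\ w\in W_m}\cZ_{x_w^{-1}E_l}.
\]
Then $\Omega_0\in\cF_\Sigma$.

All the relations here have $q$ classes. Restricting to constant columns shows that $x_w^{-1}E$ differs from every $x_{w'}^{-1}E_l$. It also shows that $x_w^{-1}E=x_{w'}^{-1}E$ exactly when $w$ and $w'$ have the same view. By Lemma \ref{independence}, the algebras $\cZ_{x_w^{-1}E}$ for different views are independent given $\cF_\Sigma$. Moreover, for a function measurable in one of them, conditioning on $\cF_\Sigma$ is the same as conditioning on $\cY$.

Likewise, on $A$, conditioning a $\cZ_E$-measurable function on $\cF$ is the same as conditioning it on $\cY$. Lemma \ref{functor}(ii) now gives
\begin{equation}\label{rowlaw}
\E[f(x_w)\mid\cF_\Sigma]=\E[f\mid\cF](x_w)
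\end{equation}
when $f$ is the product of an $\cF$-measurable and a $\cZ_E$-measurable function. By density, it holds for all bounded $\cF\vee\cZ_E$-measurable $f$.

Take the conditional law of $\Theta=\{w:x_w\in S\}$ given $\cF_\Sigma$, at a typical point of $\Omega_0$. Property (a) follows from \eqref{rowlaw}, and (c) from the conditional independence. Property (d) holds because a tuple $(w_j)$ of type $P$ gives rows $(x_{w_j})$ sampled from $P_\theta$.

For (b), compare successively
\[
\one_S(x_w),\quad\one_{D_k}(x_w),\quad\one_{D_k}(x_u),\quad\one_{D_k}(x_{w'}),\quad\one_S(x_{w'}).
\]
Each consecutive pair differs with conditional probability at most $2^{-k}$. For the outer pairs, use \eqref{approx} and \eqref{rowlaw}. For the inner pairs, note that $x_u^{-1}E=x_w^{-1}E$, so we may condition on $\cY$ instead. Then use Lemma \ref{functor}(ii) and the definition of $G_k$.

Since $m$ was arbitrary, this contradicts Lemma \ref{field}.
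\end{proof}

\section{A proof of Theorem \ref{compact} using compact extensions}\label{AppCompact}

Fix $q$ and a rational alphabet $A$, and assume that $\cB_q$ is hitting for every parameter space.

A \emph{substitution} is an internal measure-preserving map $\Xi'\times A^N\to\Xi\times A^N$ of the following form. The new parameter is a function of $\xi'$. The word is overwritten on a set of positions determined by $\xi'$, using letters determined by $\xi'$.

A \emph{system} $\cS$ assigns to each parameter space a hitting factor containing $\cB_q$, in such a way that pullback by substitutions preserves $\cS$-measurability. Substitutions preserve duals, and they preserve functions of the form $T_t^Eg$. So $\cB_q$ is a system, by Lemma \ref{basefactor}.

\subsection{Extending a system}
Fix a system $\cS$ and a graph $\Gamma$ on $A$ with at most $q$ components. Let $D$ be the relation whose classes are these components. Then $\cZ_D\subseteq\cS$.

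An \emph{$\epsilon$-reservoir} is a hyperfinite random variable $\omega$, independent of $(\xi,x)$, that marks each position as \emph{free}, as \emph{frozen}, or with an edge of $\Gamma$. The marks are independent and identically distributed, with standard probabilities. Every edge has positive probability, and a position is non-free with probability at most $\epsilon$. The variable $\omega$ may carry further randomness. Let $R$ be the set of non-free positions.

A \emph{move} acts at every position that is marked by an edge $e$ and whose letter lies in $e$. It resamples that letter from $\pi(\cdot\mid e)$. A function is \emph{invariant} if moves do not change it. If $x'$ is obtained from $x$ by a move, and $g$ is invariant with $|g|\le1$, then Cauchy--Schwarz gives
\begin{equation}\label{CS}
|\E[Fg]|^2\le\E[F(x)F(x')].
\end{equation}

To \emph{freeze $R$} is to take $(\xi,\omega,x|_R)$ as the new parameter, and to take as the new word $x$ with fresh letters on $R$. The old variables are recovered by a substitution. A function of $(\xi,\omega,x)$ is \emph{$\cS$-measurable off $R$} if it is $\cS$-measurable after freezing $R$.

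Let $\cC_\epsilon$ be the set of functions $\E_\omega[cg]$ of $(\xi,x)$, where
\begin{itemize}
\item $\omega$ is an $\epsilon$-reservoir;
\item $c$ and $g$ are internal functions of $(\xi,\omega,x)$, bounded by one;
\item $c$ is $\cS$-measurable off $R$, and $g$ is invariant.
\end{itemize}

These conditions survive changing marks to ``frozen'' at random, as long as the bound $\epsilon$ is respected. So two reservoirs can be adjusted to have the same law of marks, and then coupled to have the same marks. Tossing a coin shows that $\cC_\epsilon$ is convex. Two independent reservoirs can also be combined: keep the marks on which they agree, and make all other positions frozen. This shows that $\cC_\epsilon\cC_\epsilon\subseteq\cC_{2\epsilon}$.

Put $\cU=\bigcap_{\epsilon>0}\overline{\cC_\epsilon}$, with closures in $L^2$, and let $\cS^\Gamma$ be the sigma algebra generated by $\cU$. The set $\cU$ is convex, symmetric and closed under products. Taking $g=1$ shows that it contains every $\cS$-measurable function bounded by one. Hence $\cS\subseteq\cS^\Gamma$, and $\bigcup_KK\cU$ is an algebra that is dense in $L^2(\cS^\Gamma)$. Substitutions preserve each $\cC_\epsilon$, so they preserve $\cS^\Gamma$.

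\begin{lemma}\label{mixing}
Let $h$ be internal, bounded by one and orthogonal to $\cS^\Gamma$. Let $x'$ be obtained from $x$ by a move whose randomness is included in $\omega$. Then, after freezing $R$,
\[
\big\|\E[h(x)h(x')\mid\cS]\big\|_2\to0\qquad(\epsilon\downarrow0),
\]
uniformly over all $\epsilon$-reservoirs.
\end{lemma}

\begin{proof}
Let $c$ be an internal version of this conditional expectation. Include in $\omega$ the fresh letters used in freezing. Then $c$ is $\cS$-measurable off $R$, and $g=h(x')$ is invariant. So $\|c\|_2^2=\langle h,\E_\omega[cg]\rangle$ is the inner product of $h$ with an element of $\cC_\epsilon$.

Suppose this could be at least $\delta>0$ for every $\epsilon$. The nested weakly compact sets $\{y\in\overline{\cC_\epsilon}:\langle h,y\rangle\ge\delta\}$ would then have a common point. That point lies in $\cU$, contradicting the assumption on $h$.
\end{proof}

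\begin{lemma}\label{extfactor}
The algebra $\cS^\Gamma$ is a factor.
\end{lemma}

\begin{proof}
Let $h$ be as in Lemma \ref{mixing}. Fix a template $P=P'_\theta$ and a row $x=X^{j_0}$. It suffices to show that $\E[h(x)\prod_jy_j(X^j)]$ tends to zero with $\epsilon$, uniformly over $y_j=\E_{\omega_j}[c_jg_j]\in\cC_\epsilon$.

Take the $\omega_j$ to be independent. Mark a position free if it is free for all of them. Mark it with $e$ if all of them do so and its column is drawn from $\Delta$. Mark all other positions frozen. These marks are independent of $x$, so they define a $|J|\epsilon$-reservoir $\omega$. Include in $\omega$ the $\omega_j$, together with independent randomness that generates the columns on $R$ from $x|_R$.

A move now acts on all rows at once, and it leaves $\prod_jg_j$ unchanged. By \eqref{CS}, the square of our expectation is at most
\[
\E\Big[h(x)h(x')\prod_jc_j(X^j)c_j(X'^j)\Big].
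\]
Freeze $R$. The remaining columns are independent samples from $P$, and the $j$th factor of the product is an $\cS$-measurable function of the $j$th row. Since $\cS$ is a factor, we may replace $h(x)h(x')$ by its conditional expectation given $\cS$. Lemma \ref{mixing} applies.
\end{proof}

\begin{lemma}\label{tower}
Suppose that, for every parameter space, all duals with $s-1$ factors confusing the edges of $\Gamma_1,\dots,\Gamma_{s-1}$ respectively are $\cS$-measurable. Then all duals with one further factor, confusing the edges of $\Gamma$, are $\cS^\Gamma$-measurable.
\end{lemma}

\begin{proof}
Let $y=\E_\lambda\prod_{i\le s}g_i$ be such a dual, with $|g_i|\le1$, and let $h$ be as in Lemma \ref{mixing}. For each edge $e$ of $\Gamma$, choose a label at which $g_s$ confuses its ends. Mark each position carrying that label with $e$, with a small probability, and leave unmarked positions free. The marks form an $\epsilon$-reservoir for which $g_s$ is invariant. By \eqref{CS},
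\[
\langle h,y\rangle^2\le\E\Big[h(x)h(x')\prod_{i<s}g_i(x)g_i(x')\Big].
\]
Freeze $R$. The labels off $R$ are still independent, with a standard law of full support. Averaging the product over them gives a dual with $s-1$ factors of the assumed kind, so this average is $\cS$-measurable. By Lemma \ref{mixing}, the right side tends to zero with $\epsilon$. Thus $\langle h,y\rangle=0$.
\end{proof}

\subsection{Passing the hitting property to the extension}

\begin{proposition}\label{exthit}
The algebra $\cS^\Gamma$ is hitting. Hence $\cS^\Gamma$ is a system.
\end{proposition}

\begin{proof}
Let $S\in\cS^\Gamma$ have measure $\mu>0$, and let $P$ be a rational template. Put $\beta=\mu/(20|J|)$ and $\Pi=\E[\,\cdot\mid\cZ_D]$. Choose $K\ge1$ and $f\in K\cU$ with $\|\one_S-f\|_1\le\beta\mu/8$. By Markov's inequality, the set
\[
B_0=\{\Pi\one_S>\mu/2,\ \ \Pi|\one_S-f|<\beta/2\}\in\cS
\]
has measure at least $\mu/4$.

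\emph{Step 1: the number of colours.} Let $(c_{i\alpha})$ be any $m\times n$ matrix with entries in $[-1,1]$. Consider the vectors
\begin{equation}\label{vectors}
\Big(\frac Kn\sum_\alpha c_{i\alpha}g_\alpha\Big)_{i\le m},\qquad g\in[-1,1]^n .
\end{equation}
For the normalized $\ell^2$ norms, this linear map has Hilbert--Schmidt norm at most $K$. So at most $(8K/\beta)^2$ of its singular values exceed $\beta/8$. The vectors \eqref{vectors} can therefore be split into $r$ sets of diameter at most $\beta/2$, where $r$ depends only on $K$ and $\beta$.

Write $P=P'_\theta$ and $P'=P''_\theta$, with $P''$ a rational template. Apply Theorem \ref{colour} to $P''$ and $r$. Let $W$ be the set of words of the resulting length with empirical measure $\pi$. Let $Q$ be the law on $A^W$ of their letters at a uniform position. Then $Q_\theta$ is a rational template, and every $r$-colouring of its rows has a monochromatic $J$-tuple with joint law $P'$.

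\emph{Step 2: sampling.} Choose large standard integers $m,n$, and then a small $\epsilon\le\theta/n$. Approximate $f$ closely in $L^2$ by $K\E_\omega[cg]\in K\cC_\epsilon$. Take independent copies $\omega_1,\dots,\omega_n$, and put
\[
F(x)=\frac Kn\sum_\alpha c(\omega_\alpha,x)g(\omega_\alpha,x).
\]
The sampling error has $L^2$ norm at most $K/\sqrt n$. So $\E|F-f|$ is as small as we please.

Combine the $n$ reservoirs, and add frozen positions so that each position belongs to $R$ with probability exactly $\theta$. Let $x^1,\dots,x^m$ be obtained from $x$ by independent moves of the combined reservoir.

Let $M$ be the Markov operator of a move, averaged over the marks. At one position it fixes the functions of the $D$-class. On their orthogonal complement it has spectrum in $[1-\epsilon,1-\epsilon']$ for some standard $\epsilon'>0$, because the edges of $\Gamma$ connect each class. Hence $T_\epsilon^D\le M\le T_{\epsilon'}^D\le\Pi$, and so $M\Pi=M$. Expanding the square gives, for every bounded $\phi(\xi,x)$,
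\[
\E\Big|\frac1m\sum_i\phi(x^i)-\Pi\phi(x)\Big|^2\le\frac{\|\phi\|_2^2}m+\langle\phi,(\Pi-T_\epsilon^D)\phi\rangle .
\]
The right side is small when $m$ is large and $\epsilon$ is small. Apply this to $\phi=\one_S$ and $\phi=|\one_S-f|$. With suitable choices of $m$, $n$, $\epsilon$ and the approximation, the event
\[
G=\Big\{\frac1m\sum_i\one_S(x^i)\ge\frac\mu4,\quad\frac1m\sum_i|\one_S(x^i)-F(x^i)|\le\beta\Big\}
\]
satisfies $\Pb(B_0\setminus G)\le\mu/(16|W|)$.

\emph{Step 3: colouring.} Include the randomness of the moves in the parameter, and freeze $R$. The set $B_0$ and the $mn$ functions $c(\omega_\alpha,x^i)$ are now $\cS$-measurable. By Markov's inequality and a finite partition, there is an $\cS$-measurable set $B$ of positive measure on which
\[
\Pb(G^c\mid\cS)\le\frac1{2|W|}\qquad\text{and}\qquad|c(\omega_\alpha,x^i)-c_{i\alpha}|\le\frac\beta{4K},
\]
for some constants $c_{i\alpha}\in[-1,1]$.

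Sample rows from $Q_\theta$. Since $\cS$ is a hitting factor, all of them lie in $B\cap G$ with positive probability. For $w\in W$, let $x_w^i$ be the word that agrees with row $w$ off $R$ and with $x^i$ on $R$. By invariance, $g(\omega_\alpha,x_w^i)$ does not depend on $i$. Colour $w$ by the set from Step 1 that contains the corresponding vector \eqref{vectors}. Take a monochromatic tuple $(w_j)$ with joint law $P'$.

For any two rows in this tuple, the vectors $(F(x_{w_j}^i))_i$ are within $\beta$ in normalized $\ell^1$. So the vectors $(\one_S(x_{w_j}^i))_i$ are within $3\beta$ of each other. Each has mean at least $\mu/4$, which exceeds $3|J|\beta$. Hence some $i$ has $x_{w_j}^i\in S$ for every $j$.

There are finitely many choices of $i$ and $(w_j)$, so one fixed choice succeeds with positive probability. For that choice, the columns of $(x_{w_j}^i)_j$ are independent, and independent of $\xi$. They have law $\Delta$ on $R$ and law $P'$ off $R$, so their overall law is $P'_\theta=P$. Thus $\cS^\Gamma$ is hitting, and by Lemma \ref{extfactor} it is a system.
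\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Let $\Gamma_1,\Gamma_2,\dots$ list every graph on $A$ with at most $q$ components infinitely often. Put $\cS_0=\cB_q$ and $\cS_n=\cS_{n-1}^{\Gamma_n}$. By Proposition \ref{exthit}, these form an increasing sequence of hitting factors. By Lemma \ref{tower}, every $q$-dual is measurable with respect to some $\cS_n$. Lemma \ref{limit} shows that $\bigvee_n\cS_n$ is hitting, and hence so is $\cY_q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alam} I. Alam, \emph{Generalizing the de Finetti--Hewitt--Savage theorem}, arXiv preprint, 2020, revised 2025.

\bibitem{Albeverio} S. Albeverio, J. E. Fenstad, R. H\o egh-Krohn and T. Lindstr\o m, \emph{Nonstandard Methods in Stochastic Analysis and Mathematical Physics}, Academic Press, 1986.

\bibitem{Austin} T. Austin, \emph{Deducing the density Hales--Jewett theorem from an infinitary removal lemma}, J. Theoret. Probab. \textbf{24} (2011).

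\bibitem{BKLM} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, \emph{On inverse theorems and combinatorial lines}, Proc. FOCS, 2025.

\bibitem{BKM} A. Bhangale, S. Khot and D. Minzer, \emph{Effective bounds for restricted $3$-arithmetic progressions in $\mathbb{F}_p^n$}, Discrete Anal. (2024).

\bibitem{DS} A. De and R. A. Servedio, \emph{Efficient deterministic approximate counting for low-degree polynomial threshold functions}, Proc. STOC, 2014.

\bibitem{FR} E. Friedgut and O. Regev, \emph{Kneser graphs are like Swiss cheese}, Discrete Anal. (2018).

\bibitem{FK78} H. Furstenberg and Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. \textbf{34} (1978).

\bibitem{FK85} H. Furstenberg and Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for IP-systems and combinatorial theory}, J. Analyse Math. \textbf{45} (1985).

\bibitem{FK91} H. Furstenberg and Y. Katznelson, \emph{A density version of the Hales--Jewett theorem}, J. Analyse Math. \textbf{57} (1991).

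\bibitem{HJ} A. W. Hales and R. I. Jewett, \emph{Regularity and positional games}, Trans. Amer. Math. Soc. \textbf{106} (1963).

\bibitem{Hazla} J. H\k{a}z\l a, \emph{On arithmetic progressions in symmetric sets in finite field model}, Electron. J. Combin. \textbf{27} (2020).

\bibitem{HHM} J. H\k{a}z\l a, T. Holenstein and E. Mossel, \emph{Product space models of correlation: between noise stability and additive combinatorics}, Discrete Anal. (2018), arXiv:1509.06191.

\bibitem{HS} N. Hindman and D. Strauss, \emph{Algebra in the Stone--\v{C}ech Compactification}, 2nd ed., de Gruyter, 2012.

\bibitem{LRW} I. Leader, P. A. Russell and M. Walters, \emph{Transitive sets in Euclidean Ramsey theory}, J. Combin. Theory Ser. A \textbf{119} (2012).

\bibitem{Lifshitz} N. Lifshitz, \emph{Hypergraph removal lemmas via robust sharp threshold theorems}, Discrete Anal. (2020), arXiv:1804.00328.

\bibitem{Loeb} P. A. Loeb, \emph{Conversion from nonstandard to standard measure spaces and applications in probability theory}, Trans. Amer. Math. Soc. \textbf{211} (1975).

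\bibitem{McDiarmid} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics, Cambridge Univ. Press, 1989.

\bibitem{MOO} E. Mossel, R. O'Donnell and K. Oleszkiewicz, \emph{Noise stability of functions with low influences: invariance and optimality}, Ann. of Math. \textbf{171} (2010).

\bibitem{NR} J. Ne\v{s}et\v{r}il and V. R\"odl, \emph{The partite construction and Ramsey set systems}, Discrete Math. \textbf{75} (1989).

\bibitem{NP} D. Nualart and G. Peccati, \emph{Central limit theorems for sequences of multiple stochastic integrals}, Ann. Probab. \textbf{33} (2005).

\bibitem{OpenAI} OpenAI, \emph{A classification of finite Euclidean Ramsey configurations}, preprint, September 2026, github.com/openai/math.

\bibitem{Tao} T. Tao, \emph{A quantitative ergodic theory proof of Szemer\'edi's theorem}, Electron. J. Combin. \textbf{13} (2006).

\end{thebibliography}

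\end{document}
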